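\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\ii}{\mathbf i}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{The projective rigidity of all finite covers of Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The canonical projective structure of a closed hyperbolic $3$--manifold can
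seldom be deformed, but one may hope to deform it after passing to a finite
cover. We prove that this fails for almost all Dehn fillings on a large class
of cusped manifolds.

Assume that the $SU(2)$ characters are Zariski dense in the canonical
component of a cusped hyperbolic manifold $M$. We show that, for almost every
Dehn filling $N$ on $M$, \emph{every finite cover of $N$} is infinitesimally
projectively rigid. When $M$ has one cusp there are only finitely many
exceptional slopes. The hypothesis holds for all hyperbolic two-bridge knots
and links, and for the fundamental shadow links, whose fillings exhaust the
closed orientable $3$--manifolds. The proof combines the equidistribution of
Galois conjugates with a vanishing theorem for incomplete hyperbolic
structures.

\medskip
\noindent\emph{MSC:} 57K32; 53A20; 22E40; 11G50\\
\emph{Keywords:} Projective structures; Dehn filling; finite covers;
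equidistribution of small points.
\end{abstract}

\section{Introduction}

Through the Klein model, a hyperbolic structure on a closed $3$--manifold $N$
is also a convex projective structure. Mostow's theorem does not forbid
deformations of the latter, and they sometimes exist. Johnson and Millson
obtain them by bending along embedded totally geodesic surfaces \cite{JM}, and
Cooper, Long and Thistlethwaite found others by computation \cite{CLT1,CLT2}.
They appear to be scarce: of the 4500 manifolds examined in \cite{CLT1}, no more
than 61 deform. We refer to \cite{Benoist} for background and to \cite{Monroe}
for a recent account.

Let $\rho\colon\pi_1(N)\to PSO(3,1)\subset PGL(4,\RR)$ be the holonomy.
Following Heusener and Porti \cite{HP}, we call $N$ \emph{infinitesimally
projectively rigid} if
\[
H^1(\pi_1(N);\mathfrak{sl}(4)_{\Ad\rho})=0 .
\]
By Weil's theorem \cite{Weil}, the projective structure then has no
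deformation. Heusener and Porti prove that a cusped manifold satisfying a
relative version of this condition has infinitely many rigid Dehn fillings.
Their examples include the $1/n$--surgeries on the figure eight knot for large
$n$, and Daly has certified about two thousand surgeries on this knot
\cite{Daly}. For deformations in $SO(4,1)$ there are parallel results of
Kapovich \cite{Kapovich}, Scannell \cite{Scannell}, and Francaviglia and Porti
\cite{FP}.

These theorems give no information on finite covers, because rigidity is not
inherited by them. If $N$ contains an immersed closed totally geodesic surface,
then some finite cover can be bent \cite{Long}. Every $N$ has covers that are
Haken, that fibre, and that have large first Betti number \cite{Agol}. One
could thus expect flexibility to be one more property that always holds
virtually. There is also an analytic obstacle to proving the contrary. The
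module $\mathfrak{sl}(4)$ has a summand that is invariant under the Cartan
involution, so the Laplacian with these coefficients has no spectral gap on
$\mathbf H^3$ (cf.\ \cite{BW,BV}). The goal of this paper is to show that,
nevertheless, almost all Dehn fillings on many cusped manifolds are rigid
together with all of their covers.

\begin{definition}
A closed hyperbolic $3$--manifold is \emph{strongly projectively rigid} if all
its finite covers are infinitesimally projectively rigid.
\end{definition}

This property depends only on the commensurability class.

Let $M$ be a compact orientable $3$--manifold, bounded by $k>0$ tori, whose
interior is hyperbolic of finite volume. A \emph{canonical component} of $M$ is
a component of its $SL_2(\CC)$--character variety that contains a lift of the
complete holonomy.

\begin{definition}
The manifold $M$ is \emph{of unitary type} if the characters of
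representations into $SU(2)$ are Zariski dense in a canonical component.
\end{definition}

For $k=1$ this asks for infinitely many $SU(2)$ characters on the canonical
curve, a condition studied by Chinburg, Reid and Stover \cite{CRS}.

We write $M_s$ for the Dehn filling with coefficients $s=(s_1,\dots,s_k)$,
where each $s_i=(p_i,q_i)$ is a pair of coprime integers.

\begin{definition}\label{def:almost}
A property holds for \emph{almost every} Dehn filling if both of the following
are true.
\begin{enumerate}[(i)]
\item Among the $s$ with all $|p_i|,|q_i|\le R$, the proportion for which it
fails tends to $0$ as $R\to\infty$.
\item For all but finitely many $s_k$, for all but finitely many $s_{k-1}$,
\dots, for all but finitely many $s_1$, it holds for $s$. Each exceptional set
may depend on the slopes chosen before it.
\end{enumerate}
\end{definition}

When $k=1$ this means that there are finitely many exceptions. In general,
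(ii) allows us to take the slopes in prescribed infinite sets, for instance of
the form $1/n$. Our main result is the following.

\begin{thm}\label{thm:main}
If $M$ is of unitary type, then almost every Dehn filling on $M$ is strongly
projectively rigid.
\end{thm}

No projective rigidity of $M$ is assumed, and the hypothesis can be checked
without computing any cohomology group.

\begin{prop}\label{prop:examples}
The exteriors of all hyperbolic two-bridge knots and links, and the exteriors
of all fundamental shadow links, are of unitary type.
\end{prop}

Every closed orientable $3$--manifold is a Dehn filling on a fundamental shadow
link exterior \cite{CT}. In the case of knots we obtain:

\begin{cor}\label{cor:twobridge}
For all but finitely many surgeries $N$ on a hyperbolic two-bridge knot, no
finite cover of $N$ admits a deformation of its canonical projective structure,
even an infinitesimal one.
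\end{cor}

This applies in particular to the homology spheres obtained from the figure
eight knot. All but finitely many of the manifolds in the corollary are
non-arithmetic, as their volumes are bounded \cite{Borel}. Some hypothesis is
needed in Theorem~\ref{thm:main}: the examples of Neumann and Reid \cite{NR}
yield cusped manifolds with a closed totally geodesic surface that remains
totally geodesic in all long fillings.

\medskip

The proof applies to infinitely many coefficient systems at once. Let $V_n$ be
the $n$th symmetric power of $\CC^2$. The irreducible complex representations
of the real Lie group $PSL_2(\CC)$ are the $V_{a,b}=V_a\otimes\overline V_b$
with $a+b$ even. For a cocompact lattice, the first cohomology with
coefficients in $V_{a,b}$ vanishes if $a\ne b$, by Raghunathan's theorem
\cite{Raghunathan,BW}. We treat half of the remaining cases.

\begin{thm}\label{thm:coefficients}
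If $M$ is of unitary type, then almost every Dehn filling $N$ on $M$ satisfies
\[
H^1(\Gamma;V_{n,n})=0
\]
for every even $n\ge2$ and every subgroup $\Gamma<\pi_1(N)$ of finite index.
\end{thm}

The complexifications of $\mathfrak{sl}(4)$ and of $\mathfrak{su}(3,1)$ are
both isomorphic to $V_{2,0}\oplus V_{0,2}\oplus V_{2,2}$ (cf.\
\cite{JM,CLT2}). Hence Theorem~\ref{thm:coefficients} implies
Theorem~\ref{thm:main}, and the same covers are also rigid in complex hyperbolic
geometry. Our method does not cover odd $n$, and so it does not cover
$SO(4,1)$. We give no bound on the exceptional slopes.

\medskip

The module $V_{n,n}$ is built from the pair $(\rho,\bar\rho)$, and the
dimension of its cohomology does not change if we apply an automorphism of
$\Qb$ to this pair. If some automorphism fixed $\rho$ and made $\bar\rho$
unitary, then Raghunathan's argument would give the vanishing for all covers.
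Conjugating the coefficients in this way is classical for arithmetic groups,
where it underlies the purity of weights \cite{Clozel}. It requires a knowledge
of the Galois group of the trace field, which we do not have for Dehn fillings.
We replace it by two results. In their statements, $\{\rho_u\}_{u\in U}$ is
Thurston's family of deformations of the complete holonomy of $M$, and $\rho_s$
is the member of this family that gives the holonomy of $M_s$.

\begin{thm}\label{thm:galois}
Let $M$ be of unitary type and let $U_0\subset U$ be a neighborhood of $0$. For
almost every $s$ there is an automorphism $\sigma$ of $\Qb$ such that:
\begin{enumerate}[(i)]
\item $\sigma\rho_s$ is conjugate to $\rho_u$, with $u\in U_0$ and all
$u_i\neq0$;
\item $\sigma\bar\rho_s$ is conjugate into $SU(2)$.
\end{enumerate}
\end{thm}

The representation in (i) is the holonomy of a cone structure on $M_s$ whose
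cone angles are multiples of $2\pi$, usually very large ones. The second result
is a vanishing theorem for such structures. It holds for every cusped manifold.

\begin{thm}\label{thm:vanishing}
There is a neighborhood $U_0\subset U$ of $0$ with the following property. Let
$u\in U_0$ have all $u_i\ne0$, let $n\ge2$ be even, let $W$ be a finite
dimensional unitary representation of $\pi_1(M)$, and put
$E=V_n(\rho_u)\otimes W$. Then, for any slopes $\gamma_1,\dots,\gamma_k$, one on
each boundary torus, the restriction
\[
H^1(M;E)\to H^1(\gamma_1;E)\oplus\dots\oplus H^1(\gamma_k;E)
\]
is injective.
\end{thm}

The point is that $U_0$ depends neither on $W$ nor on $n$. For $n=2$ and
trivial $W$ the statement is part of Thurston's Dehn filling theorem, and
Hodgson and Kerckhoff made it quantitative by harmonic methods \cite{HK}.
Menal-Ferrer and Porti treat all $n$ at the complete structure \cite{MP}.

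Theorem~\ref{thm:galois} rests on the equidistribution theorem of Yuan and
Zhang \cite{Yuan,YZ} and on Maurin's theorem \cite{Maurin}. We apply them to
the product of the canonical component with its complex conjugate. The height
bound that we need is of the kind proved in \cite{BMZ,Habegger}. Such bounds
were applied to Dehn fillings by Jeon \cite{Jeon} and by March\'e and Maurin
\cite{MM}. Heights with real coefficients are used in a similar way by DeMarco
and Mavraki for elliptic surfaces \cite{DM}.

\medskip

The paper is organized as follows. Section~\ref{sec:slice} fixes the notation
for Thurston's slice, and Section~\ref{sec:coeff} recalls the Weitzenb\"ock
inequality. Section~\ref{sec:torus} contains an estimate on the boundary torus,
from which we deduce Theorem~\ref{thm:vanishing} in
Section~\ref{sec:vanishing}. In Section~\ref{sec:algebraic} we show that almost
no Dehn filling lies in a given real algebraic subset of the canonical
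component. Theorems~\ref{thm:galois} and~\ref{thm:coefficients} are proved in
Section~\ref{sec:galois}, and Proposition~\ref{prop:examples} in
Section~\ref{sec:examples}.

\section{Thurston's slice and its complex conjugate}\label{sec:slice}

Let $T_1,\dots,T_k$ be the boundary tori of $M$, and let $\mu_i,\lambda_i$ be a
basis of $\pi_1(T_i)$. We fix a lift $\rho_0$ of the complete holonomy to
$SL_2(\CC)$, and we denote its canonical component by $X$. If $M$ is of unitary
type, we choose $\rho_0$ so that the $SU(2)$ characters are Zariski dense
in~$X$.

\begin{thm}[Thurston \cite{Thurston}, cf.\ \cite{NZ} and
{\cite[App.~B]{BP}}]\label{thm:thurston}
There are a polydisc $U\subset\CC^k$ centered at $0$, a holomorphic family of
irreducible representations $\rho_u\colon\pi_1(M)\to SL_2(\CC)$ through
$\rho_0$, and holomorphic functions $\tau_i\colon U\to\CC\setminus\RR$, with the
following properties. Put $v_i=\tau_i(u)\,u_i$.
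\begin{enumerate}[(i)]
\item The matrices $\rho_u(\mu_i)$ and $\rho_u(\lambda_i)$ have a common
eigenvector, with eigenvalues $\pm e^{u_i/2}$ and $\pm e^{v_i/2}$.
\item The characters $\chi_u$ of the $\rho_u$ fill a neighborhood of $\chi_0$
in the character variety, on which the traces of the $\mu_i$ are coordinates.
Both $\chi_u$ and the $\tau_i(u)$ are even in each coordinate of $u$.
\item If each $s_i$ avoids a certain finite set, then the equations
\begin{equation}\label{eqn:filling}
p_iu_i+q_iv_i=2\pi\ii,\qquad i=1,\dots,k,
\end{equation}
have a unique solution $u(s)\in U$, and $\rho_s=\rho_{u(s)}$ projects to the
holonomy of a hyperbolic structure on $M_s$.
\end{enumerate}
\end{thm}

We consider only coefficients $s$ as in (iii). The traces of $\rho_s$ are
algebraic by Mostow rigidity, so we conjugate $\rho_s$ into $SL_2(\Qb)$, where
$\Qb\subset\CC$.

\subsection{The variety of pairs}

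Let $Y\subset X\times(\CC^*)^{2k}$ be the Zariski closure of the set of points
\[
y(u)=(\chi_u,e^{u_1},e^{v_1},\dots,e^{u_k},e^{v_k}),\qquad u\in U,
\]
and denote the last coordinates by $z_1,w_1,\dots,z_k,w_k$. On $Y$ we have
\begin{equation}\label{eqn:eigen}
\chi(\mu_i^p\lambda_i^q)^2=z_i^pw_i^q+z_i^{-p}w_i^{-q}+2,\qquad p,q\in\ZZ .
\end{equation}
For a given $\chi$, these equations determine each pair $(z_i,w_i)$ up to
inversion. By Theorem~\ref{thm:thurston}(ii), all their solutions near $y(0)$
are of the form $y(u)$. Therefore $Y$ is the irreducible component through
$y(0)$ of the variety that they define. It is finite over $X$, it has dimension
$k$, it is defined over a number field, and $u\mapsto y(u)$ is a chart at
$y(0)$.

Let $\overline Y$ be the complex conjugate variety, and set
\[
Z=Y\times\overline Y,\qquad y_s=y(u(s)),\qquad P_s=(y_s,\bar y_s)\in Z(\Qb).
\]
We write $z_{k+i},w_{k+i}$ for the coordinates on the second factor, and we put
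$(p_{k+i},q_{k+i})=(p_i,q_i)$. By \eqref{eqn:filling},
\begin{equation}\label{eqn:relations}
z_i^{p_i}w_i^{q_i}=1\quad\text{at }P_s,\qquad i=1,\dots,2k .
\end{equation}

\subsection{The ends}\label{subsec:ends}

We fix one end and drop its index. In the upper half space
$\{(z,h)\mid z\in\CC,\ h>0\}$, we normalize so that $\rho_0(\mu)$ is the
translation by some $c>0$, and so that $\{h\ge1/2\}$ covers an embedded cusp
neighborhood, disjoint from those of the other ends. Put
\[
\delta=u/c,\qquad \Lambda=c\,(\ZZ+\tau\ZZ),\qquad
A=\begin{pmatrix}\delta/2&1\\0&-\delta/2\end{pmatrix},
\]
and identify $\pi_1(T)$ with $\Lambda$. After a conjugation that depends
continuously on $u$, we have $\rho_u(g)=\pm\exp(gA)$ for $g\in\Lambda$. The map
\begin{equation}\label{eqn:dev}
(z,h)\mapsto\exp(zA)\cdot(0,h)=
\Big(\frac{e^{\delta z}-1}{\delta},\ h\,|e^{\delta z}|\Big)
\end{equation}
is an equivariant local diffeomorphism. It depends smoothly on $u$, and it is
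the identity for $u=0$. By the usual deformation argument on a compact core
(cf.\ \cite[App.~B]{BP}), for small $u$ there is a hyperbolic metric $g_u$ on
the interior of $M$, with holonomy $\rho_u$, whose developing map on
$\{h\ge1\}$ is \eqref{eqn:dev} in each end. With $r=\log h$, on
$\CC/\Lambda\times[0,\infty)$ we have
\[
g_u=e^{-2r}|dz|^2+\big(dr+\Re(\delta\,dz)\big)^2 .
\]
Let $M(R)$ be the compact manifold obtained by removing $\{r>R\}$ from each end.
If
\begin{equation}\label{eqn:small}
|\delta|\,e^R\le1/2\quad\text{in every end,}
\end{equation}
then on $0\le r\le R$ the metric $g_u$ is $2$--bi-Lipschitz to
$e^{-2r}|dz|^2+dr^2$. In particular $|dr|\le2$ there.

\section{The coefficient systems}\label{sec:coeff}

From now on $n=2j$, where $j\ge1$ is an integer. Then $V_n$ is a representation
of $PSL_2(\CC)$. For an $SU(2)$--invariant Hermitian product, it has an
orthonormal basis $e_{-j},\dots,e_j$ in which the matrix $A$ acts by
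\begin{equation}\label{eqn:weights}
Ae_{m-1}=\delta\,(m-1)\,e_{m-1}+c_me_m,\qquad c_m=\sqrt{(j+m)(j-m+1)} .
\end{equation}
We call $m$ the \emph{weight} of $e_m$. Notice that $A$ never lowers weights.

\subsection{The Weitzenb\"ock inequality}

Let $o=(0,1)\in\mathbf H^3$ be the point fixed by $SU(2)$. Each point $go$ of
$\mathbf H^3$ defines a norm $v\mapsto|g^{-1}v|$ on $V_n$. Through the
developing map of $g_u$, this gives a Hermitian metric on the flat bundle
$E=V_n(\rho_u)\otimes W$, for any unitary $W$. We denote the flat differential
by $\nabla$ and its formal adjoint by $\nabla^*$. The following inequality is
due to Matsushima--Murakami and Raghunathan \cite{MatMur,Raghunathan}, see also
\cite{MP}. We recall the computation because we need the constant.

\begin{lemma}\label{lem:bochner}
Every compactly supported Lipschitz $1$--form $\beta$ with values in $E$
satisfies
\[
\norm{\nabla\beta}^2+\norm{\nabla^*\beta}^2\ge j^2\norm\beta^2 .
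\]
\end{lemma}

\begin{proof}
In a local orthonormal coframe $\omega^1,\omega^2,\omega^3$ we have
$\nabla=D+\Theta$. Here $D$ comes from a unitary connection, and
$\Theta=\sum_a\omega^a\wedge J_a$ is parallel, where $J_1,J_2,J_3$ are the
Hermitian angular momentum operators of spin $j$. The formula of Matsushima and
Murakami reads
\[
\nabla\nabla^*+\nabla^*\nabla=DD^*+D^*D+H,\qquad
H=\Theta\Theta^*+\Theta^*\Theta .
\]
It is a local identity, and $W$ is locally trivial as a Hermitian flat bundle.
If $\iota_b$ is the contraction dual to $\omega^b$, then on $1$--forms
\[
H=\sum_aJ_a^2+\sum_{a,b}\omega^a\wedge\iota_b\,[J_a,J_b]
=j(j+1)-\sum_aS_a\otimes J_a ,
\]
where the $S_a$ are the operators of spin one. By the Clebsch--Gordan rule, the
eigenvalues of the last sum are $j$, $-1$ and $-j-1$. Hence $H\ge j^2$.
\end{proof}

If $\nabla\alpha=0$ and $\nabla^*\alpha=0$, and $f$ is a real function, then
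$|\nabla(f\alpha)|^2+|\nabla^*(f\alpha)|^2=|df|^2|\alpha|^2$. So, for Lipschitz
$f$ with compact support,
\begin{equation}\label{eqn:agmon}
j\,\norm{f\alpha}\le\big\lVert\,|df|\,\alpha\big\rVert .
\end{equation}

\subsection{The flat bundle on an end}

A section of $E$ over an end is an equivariant function with values in
$V_n\otimes W$, and we write it as $\exp(zA)\varphi(z,r)$. Then
$\varphi(z+g,r)=W(g)\varphi(z,r)$ for $g\in\Lambda$, and
\begin{equation}\label{eqn:connection}
\nabla\varphi=d\varphi+A\varphi\,dz .
\end{equation}
By \eqref{eqn:dev}, the norm of this section is that of $\varphi$ at the point
$(0,e^r)$. In other words, the components $\varphi_m$ of distinct weights are
orthogonal, and
\begin{equation}\label{eqn:norm}
|\varphi|_E^2=\sum_me^{-2mr}|\varphi_m|^2 .
\end{equation}

\section{The cohomology of the torus}\label{sec:torus}

In this section $T=\CC/\Lambda$, $W$ is a finite dimensional unitary
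representation of $\Lambda$, and $0<|\delta|\le1$. We consider the flat bundle
over $T$ defined by \eqref{eqn:connection}. The $L^2$ norms are taken for the
area form of $\CC$ and the constant metric on $V_n\otimes W$, with
$|P\,dz+Q\,d\bar z|^2=|P|^2+|Q|^2$. Here and in the next section, $C$ denotes
absolute constants, which may change from line to line.

By \eqref{eqn:norm}, it is the negative weights that grow along the end. The
next lemma removes them at a controlled cost. It is the only place where the
slope and the parity of $n$ are used.

\begin{lemma}\label{lem:torus}
Let $\beta$ be a smooth closed $1$--form on $T$ whose restriction to some
essential simple closed curve $\gamma$ is exact. Then there is a smooth section
$\eta$ such that $\beta-\nabla\eta$ has no component of negative weight, and
\[
\norm\eta+\norm{\nabla\eta}\le C^j\norm\beta .
\]
\end{lemma}

\begin{proof}
By splitting $W$ orthogonally, we may assume that it is a character. We expand
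in the functions $e^{\ii\xi}$, where $\xi$ runs over the real linear forms on
$\CC$ with $e^{\ii\xi(g)}=W(g)$ for $g\in\Lambda$. This expansion is orthogonal
and commutes with $\nabla$, so we construct $\eta$ one frequency at a time.

Write $\ii\,d\xi=a\,dz+b\,d\bar z$. Since $\xi$ is real, $|a|=|b|$. For
$S\in V_n$,
\[
\nabla(e^{\ii\xi}S)=e^{\ii\xi}\big((a+A)S\,dz+bS\,d\bar z\big).
\]
Let $\beta_\xi=e^{\ii\xi}(P\,dz+Q\,d\bar z)$ be the component of $\beta$. As it
is closed,
\[
(a+A)Q=bP .
\]
If $|b|\ge1$, we take $\eta_\xi=e^{\ii\xi}Q/b$. Then $\nabla\eta_\xi=\beta_\xi$
and $\norm{\eta_\xi}\le\norm{\beta_\xi}$. Only finitely many frequencies remain,
so $\eta$ will be smooth.

Assume $|b|<1$. We claim that there is $S=\sum S_me_m$ such that
$\beta_\xi-\nabla(e^{\ii\xi}S)$ has no negative weight, and
\begin{equation}\label{eqn:recursion}
c_0|S_{-1}|\le|P_0|+|Q_0|,\qquad
c_mS_{m-1}=P_m-(a+\delta m)S_m\quad(-j<m<0).
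\end{equation}

When $b\ne0$, let $S=Q/b$. Then $\nabla(e^{\ii\xi}S)=\beta_\xi$, and in
particular $(a+A)S=P$. The components of negative weight of this equation give
the second part of \eqref{eqn:recursion}. Its component of weight zero is
$c_0S_{-1}=P_0-(a/b)Q_0$, which gives the first part.

When $b=0$, the character $W$ is trivial and $AQ=0$. The eigenvalues $\delta m$
of $A$ are distinct, so $V_n=\operatorname{Im}A\oplus\ker A$. By
\eqref{eqn:weights}, $\ker A$ is spanned by a vector $\hat e$ that is the sum of
$e_0$ and of terms of positive weight. Write $P=AS+p\,\hat e$ and
$Q=q\,\hat e$, so that
\[
\beta_0=\nabla S+\hat e\,(p\,dz+q\,d\bar z).
\]
The projection onto $\ker A$ along $\operatorname{Im}A$ is a flat map onto the
trivial line bundle. It sends $\beta$ to a closed scalar form with constant term
$p\,dz+q\,d\bar z$. By hypothesis the period of this form along $\gamma$ is
zero. Thus $pg+q\bar g=0$ for some $g\in\Lambda\setminus\{0\}$, and so
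$|p|=|q|=|Q_0|$. The equation $P=AS+p\,\hat e$ now gives $c_0S_{-1}=P_0-p$ in
weight zero, and the rest of \eqref{eqn:recursion} in negative weights. This
proves the claim.

Let $S^-$ be the part of $S$ of negative weight, and take
$\eta_\xi=e^{\ii\xi}S^-$. Since $A$ does not lower weights,
$\beta_\xi-\nabla\eta_\xi$ still has no negative weight. For $-j<m\le0$ we have
$c_m\ge j+m\geq1$ and $|a+\delta m|\le j$. With $x=(|P|^2+|Q|^2)^{1/2}$,
\eqref{eqn:recursion} gives
\[
|S_{-1}|\le2x,\qquad |S_{m-1}|\le x+\frac j{j+m}\,|S_m|\quad(-j<m<0).
\]
Hence, for all $m<0$,
\[
|S_m|\le(j+1)\,\frac{j^{j-1}}{(j-1)!}\,x\le(j+1)\,e^jx .
\]
Finally $|b|<1$ and the operator norm of $a+A$ is at most $2j+2$. The estimate
follows.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

The proof of Theorem~\ref{thm:vanishing} compares two estimates. A harmonic form
must grow along the ends at a rate proportional to $j$. On the other hand, a
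class that vanishes on the slopes has a representative that hardly grows at all.
In both lemmas, $R\ge3$ and $u$ satisfies \eqref{eqn:small}.

\begin{lemma}\label{lem:growth}
If $\alpha$ is a smooth $1$--form on $M(R)$ with $\nabla\alpha=0$ and
$\nabla^*\alpha=0$, then
\[
\norm\alpha_{M(1)}\le3\,e^{-j(R-2)/4}\,\norm\alpha_{M(R)} .
\]
\end{lemma}

\begin{proof}
Let $f$ be the continuous function that equals $1$ on $M(1)$, equals
$e^{-j(r-1)/4}$ for $1\le r\le R-1$, and decreases affinely to $0$ on $[R-1,R]$.
It vanishes on $\partial M(R)$, so \eqref{eqn:agmon} applies to it by
approximation. We have $|df|\le jf/2$ on $M(R-1)$, and
$|df|\le2e^{-j(R-2)/4}$ elsewhere. Therefore
\[
\tfrac34\,j^2\norm{f\alpha}^2\le4\,e^{-j(R-2)/2}\,\norm\alpha^2_{M(R)} .
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:competitor}
Assume that all $u_i\neq0$. Let $\alpha$ be a smooth closed $1$--form on $M(R)$
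whose restriction to each $\gamma_i$ is exact. Then there is a Lipschitz section
$\psi$ such that
\[
\norm{\alpha-\nabla\psi}_{M(R)}\le C^j\sqrt R\;\norm\alpha_{M(1)} .
\]
\end{lemma}

\begin{proof}
We work in one end at a time, and we regard sections and forms on $T$ as objects
on the end that do not depend on $r$. Up to absolute constants, the volume form
is $e^{-2r}dr$ times the area form of $\CC$, and $|dz|$ is $e^r$. So, by
\eqref{eqn:norm}, a $1$--form $\beta$ on $T$ has squared norm comparable to
\begin{equation}\label{eqn:slab}
\sum_m\norm{\beta_m}^2\int_Ie^{-2mr}\,dr
\end{equation}
on a slab $T\times I$ with $I\subset[0,R]$. On $T\times[0,2]$, the metrics of
this section and of Section~\ref{sec:torus} differ by a factor of at most $C^j$.

By averaging, there is $r_0\in[0,1]$ such that the restriction $\beta$ of
$\alpha$ to $T\times\{r_0\}$ satisfies $\norm\beta\le C^j\norm\alpha_{M(1)}$.
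Since $\alpha$ is closed and \eqref{eqn:connection} does not involve $r$, for
$r\ge r_0$ we have
\[
\alpha=\beta+\nabla\psi_0,\qquad
\psi_0=\int_{r_0}^r\alpha(\partial_r)\,dr .
\]
Let $\eta$ be given by Lemma~\ref{lem:torus}. Let $\kappa(r)$ decrease affinely
from $1$ at $r_0$ to $0$ at $2$, and vanish afterwards. We define
$\psi=\psi_0+(1-\kappa)\eta$ for $r\ge r_0$ in each end, and $\psi=0$ on the
rest of $M(R)$. For $r\ge r_0$,
\[
\alpha-\nabla\psi=(\beta-\nabla\eta)+\nabla(\kappa\eta).
\]
The first term has only weights $m\ge0$, so its norm is at most
$C^j\sqrt R\,\norm\beta$ by \eqref{eqn:slab}. The second is supported in
$r\le2$, and its norm is at most $C^j\norm\beta$. The rest of $M(R)$ is
contained in $M(1)$, and there $\alpha-\nabla\psi=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $C\ge1$ be the constant of Lemma~\ref{lem:competitor}. Fix $R\ge3$ such that
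$3C\sqrt R\,e^{-(R-2)/4}<1$. Let $U_0$ be a neighborhood of $0$ on which $g_u$
is defined and \eqref{eqn:small} holds. These choices involve neither $j$ nor
$W$.

Consider a class in $H^1(M;E)=H^1(M(R);E)$ that vanishes on all the $\gamma_i$.
By Hodge theory with absolute boundary conditions, it has a smooth
representative $\alpha$ on $M(R)$ that is orthogonal to $\nabla\psi$ for every
Lipschitz section $\psi$. Thus $\nabla^*\alpha=0$, and
$\norm\alpha_{M(R)}\le\norm{\alpha-\nabla\psi}_{M(R)}$ for every $\psi$. By
Lemmas~\ref{lem:competitor} and~\ref{lem:growth},
\[
\norm\alpha_{M(R)}\le3\,C^j\sqrt R\,e^{-j(R-2)/4}\,\norm\alpha_{M(R)} .
\]
The factor on the right is less than $1$ for every $j\ge1$. Hence $\alpha=0$.
\end{proof}

\section{Dehn fillings in real algebraic subsets}\label{sec:algebraic}

A hypersurface of $Z=Y\times\overline Y$ cuts out a real algebraic subset of
$Y$. In this section we show that such a subset contains few Dehn fillings.

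\begin{prop}\label{prop:generic}
If $F$ is a nonzero regular function on $Z$, defined over $\Qb$, then
$F(P_s)\ne0$ for almost every $s$.
\end{prop}

We verify the two conditions of Definition~\ref{def:almost} separately. For the
second one we use the following theorem.

\begin{thm}[Maurin \cite{Maurin}]\label{thm:maurin}
Let $\mathcal C\subset(\CC^*)^d$ be an irreducible curve defined over $\Qb$, and
let $L\subset\ZZ^d$ be the group of monomials that are identically $1$ on
$\mathcal C$. Then there are only finitely many points of $\mathcal C$ at which
the monomials with value $1$ form a group of rank at least
$\operatorname{rank}L+2$.
\end{thm}

The theorem is usually stated for $L=0$. The general case follows by a monomial
change of coordinates.

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
\emph{Condition (i).} The function $\phi(u)=F(y(u),\overline{y(u)})$ is real
analytic. It is not identically zero, because its complexification is the
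restriction of $F$ to an open subset of the irreducible variety $Z$. Let
$\phi_d$ be its nonzero homogeneous Taylor term of lowest degree at $0$.

Fix $\varepsilon>0$. The coefficients $s$ of size at most $R$ with some
$|s_i|\le\varepsilon R$ form a proportion $O(\varepsilon^2)$ of the total. For
the others, \eqref{eqn:filling} gives
\[
R\,u_i(s)=\frac{2\pi\ii}{(p_i+q_i\tau_i(0))/R}+O(1/R).
\]
If $\phi(u(s))=0$, then $\phi_d(R\,u(s))=O(1/R)$. Hence $s/R$ lies within
distance $o(1)$ of the compact set
\[
\Big\{(a_i,b_i)\in[-1,1]^{2k}\ \Big|\ |(a_i,b_i)|\ge\varepsilon,\ \
\phi_d\Big(\Big(\frac{2\pi\ii}{a_i+b_i\tau_i(0)}\Big)_i\Big)=0\Big\}.
\]
This set has measure zero, so there are only $o(R^{2k})$ such $s$. We conclude
by letting $\varepsilon\to0$.

\medskip
\emph{Condition (ii).} We argue by induction on $k$, using only the following
data. The variety $Y$ is irreducible over $\Qb$, with a smooth algebraic base
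point $y_0$ at which the units $z_i,w_i$ equal $1$. The functions
$u_i=\log z_i$ are local coordinates, and $v_i=\log w_i=\tau_iu_i$ with $\tau_i$
holomorphic and not real. The function $F$ is nonzero, rational, and regular at
$(y_0,\bar y_0)$. For long slopes, $y_s$ is the solution of
\eqref{eqn:filling} near $y_0$. It exists and is unique, because
$u\mapsto(2\pi\ii/(p_i+q_i\tau_i(u)))_i$ is then a contraction of a small
polydisc.

Let $k=1$, and suppose that $F(P_s)=0$ for infinitely many $s=(p,q)$. Then the
points
\[
(e^u,e^v,e^{\bar u},e^{\bar v}),\qquad u=u(s),\ v=v(s),
\]
for infinitely many of these $s$, lie on an irreducible curve
$\mathcal C\subset(\CC^*)^4$ defined over $\Qb$. They are distinct and they tend
to the identity. Let $L$ be as in Theorem~\ref{thm:maurin}. Since $u,v\to0$ and
$L$ is finitely generated, all but finitely many of these $s$ satisfy
\begin{equation}\label{eqn:linear}
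au+bv+c\bar u+d\bar v=0\qquad\text{for all }(a,b,c,d)\in L .
\end{equation}
As $v/u$ is not real, the vector $(\Re u,\Re v)$ is nonzero. It is orthogonal to
$(p,q)$ by \eqref{eqn:filling}, and to $(a+c,b+d)$ by \eqref{eqn:linear}. There
are infinitely many directions $(p,q)$, so $a+c=b+d=0$ for every element of $L$.

Now suppose that $x\,(p,q,0,0)+x'\,(0,0,p,q)\in L$. We have just seen that
$x+x'=0$. By \eqref{eqn:filling} and \eqref{eqn:linear} we also have
$2\pi\ii\,(x-x')=0$. Hence the two relations \eqref{eqn:relations} are
independent modulo $L$. This contradicts Theorem~\ref{thm:maurin}.

Let $k>1$. Let $Y'$ be the component of $\{z_1=1\}$ through $y_0$. It carries
data of the same kind for the indices $2,\dots,k$. Expand $F$ in the local
coordinates $z_1,\dots,z_{2k}$ of $Z$:
\[
F=\sum_{a,b\ge0}F_{ab}\,(z_1-1)^a(z_{k+1}-1)^b .
\]
Each $F_{ab}$ is the restriction of a partial derivative of $F$, up to a
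constant factor. So it is a rational function on $Y'\times\overline{Y'}$,
regular at the base point. Choose $F_{ab}\not\equiv0$ with $a+b$ minimal. By
induction, $F_{ab}(P_{s'})\ne0$ when $s'=(s_2,\dots,s_k)$ is chosen as in
Definition~\ref{def:almost}(ii).

For such an $s'$, with long slopes, the equations \eqref{eqn:filling} for
$i\ge2$ define a graph over the $u_1$--axis. This graph is an open subset of an
irreducible curve $Y''\subset Y$ through $y_{s'}$, which carries data of the
same kind for the index $1$. By the minimality of $a+b$, the coefficient of
$(z_1-1)^a(z_{k+1}-1)^b$ in the restriction of $F$ to
$Y''\times\overline{Y''}$ is $F_{ab}(P_{s'})$. So this restriction is nonzero,
and the case $k=1$ gives $F(P_s)\ne0$ for all but finitely many $s_1$.
\end{proof}

\begin{remark}
We used that the slopes have infinitely many directions. The orbifold fillings
$(n,0)$ on the figure eight knot all have the same direction, and they do lie on
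a real algebraic curve. For large $n$ they are projectively flexible \cite{HP}.
\end{remark}

\section{The Galois conjugates of a Dehn filling}\label{sec:galois}

Fix a number field $K\subset\CC$, not contained in $\RR$, over which $Y$ and
$\overline Y$ are defined. A sequence in $Z(\Qb)$ is \emph{generic} if every
proper closed $K$--subvariety contains only finitely many of its terms.

\subsection{Heights attached to real slopes}

We use the theory of adelic line bundles on quasi-projective varieties. The
following statements are the height inequality and the equidistribution theorem
of \cite[\S1.3 and Ch.~5]{YZ}.

\begin{thm}[Yuan--Zhang]\label{thm:yz}
Let $Z$ be a quasi-projective variety of dimension $d$ over $K$. Let
$\mathcal L$ be a nef adelic line bundle on $Z$ whose geometric degree
$\deg\mathcal L$ is positive.
\begin{enumerate}[(i)]
\item For every adelic line bundle $\mathcal L'$, there are $\varepsilon>0$ and
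a nonempty Zariski open subset of $Z$ on which
$h_{\mathcal L}\ge\varepsilon\,h_{\mathcal L'}-1$.
\item If $(P_\nu)$ is a generic sequence and $h_{\mathcal L}(P_\nu)$ tends to
\[
h_{\mathcal L}(Z)=\frac{\mathcal L^{d+1}}{(d+1)\deg\mathcal L},
\]
then the $\Gal(\Qb/K)$--orbits of the $P_\nu$ equidistribute in $Z(\CC)$ for the
measure $c_1(\mathcal L)^d/\deg\mathcal L$.
\end{enumerate}
\end{thm}

We return to $Z=Y\times\overline Y$. Let $\theta=(a_i,b_i)_{i\le k}$ be a
$k$--tuple of nonzero vectors of $\RR^2$, and put
$(a_{k+i},b_{k+i})=(a_i,b_i)$. At each place $\mathfrak p$ of $K$, consider the
functions
\[
G_\theta=\sum_{i=1}^{2k}\big|\,a_i\log|z_i|_{\mathfrak p}
+b_i\log|w_i|_{\mathfrak p}\big|,
\qquad
G=\sum_{i=1}^{2k}\big(\big|\log|z_i|_{\mathfrak p}\big|
+\big|\log|w_i|_{\mathfrak p}\big|\big).
\]
Averaging over Galois orbits and summing over the places, we obtain heights
$h_\theta$ and $h$ on $Z(\Qb)$. The second is the height of an adelic line
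bundle, namely of the pull-back of the boundary divisor of
$(\mathbf P^1)^{4k}$. Clearly
\begin{equation}\label{eqn:lipschitz}
|G_\theta-G_{\theta'}|\le|\theta-\theta'|\,G,\qquad
|h_\theta-h_{\theta'}|\le|\theta-\theta'|\,h .
\end{equation}
On $Z(\CC)$ we also use the locally defined holomorphic functions
\[
\zeta_i^\theta=a_i\log z_i+b_i\log w_i .
\]
Their real parts and their differentials do not depend on the branches. Near
$y(0)$ we have $\zeta_i^\theta=(a_i+b_i\tau_i)\,u_i$, and $a_i+b_i\tau_i\ne0$.
So $\zeta_1^\theta,\dots,\zeta_k^\theta$ are coordinates on $Y$ at $y(0)$.
Similarly, the other $k$ functions are coordinates on $\overline Y$ at the
conjugate point.

\begin{lemma}\label{lem:bundle}
There is a nef adelic line bundle $\mathcal L_\theta$ on $Z$, with height
$h_\theta$, such that $\deg\mathcal L_\theta>0$ and $h_\theta(Z)=0$. On any open
set where the $\zeta_i^\theta$ are coordinates, the measure
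$c_1(\mathcal L_\theta)^{2k}$ is a positive multiple of the Lebesgue measure on
$\{\Re\zeta^\theta=0\}$.
\end{lemma}

\begin{proof}
On $\mathbf P^1_\ZZ$, the divisor $[0]+[\infty]$ with Green function
$|\log|t||$ is nef. The sum of its pull-backs to $(\mathbf P^1)^{2k}$ is nef,
and its top arithmetic self-intersection is zero, because the metric is the
canonical one. For integral $\theta$, let $\mathcal L_\theta$ be the pull-back
of this sum by the map $(z_i^{a_i}w_i^{b_i})_i$. It is nef, its Green function
is $G_\theta$, and $\mathcal L_\theta^{2k+1}=0$. We extend the definition to
rational $\theta$ by homogeneity.

By \eqref{eqn:lipschitz}, when rational $\theta'$ tend to $\theta$, the
$\mathcal L_{\theta'}$ converge in the boundary topology of \cite{YZ}. Their
limit $\mathcal L_\theta$ is nef. Its intersection numbers and its measure are
the limits of those of the $\mathcal L_{\theta'}$. In particular
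$\mathcal L_\theta^{2k+1}=0$.

At the complex place, the $G_{\theta'}$ are continuous and plurisubharmonic, and
they converge locally uniformly. So on the smooth loc of $Z(\CC)$ the measure
of $\mathcal L_\theta$ is, up to a constant, the Bedford--Taylor measure
\[
\Big(dd^c\sum_i|\Re\zeta_i^\theta|\Big)^{2k}.
\]
In the coordinates $\zeta^\theta$ this is a positive multiple of the Lebesgue
measure on $\{\Re\zeta^\theta=0\}$. It is nonzero near
$(y(0),\overline{y(0)})$. The mass of a weak limit is at most the limit of the
masses, so $\deg\mathcal L_\theta>0$.
\end{proof}

\subsection{The unitary locus}

In the next lemma, $\zeta^\theta$ stands for
$(\zeta^\theta_{k+1},\dots,\zeta^\theta_{2k})$, regarded as a map on
$\overline Y$. A point of $\overline Y$ is \emph{unitary} if its character is
that of a representation into $SU(2)$.

\begin{lemma}\label{lem:unitary}
Assume that $M$ is of unitary type. There is an open set
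$D\subset\overline Y(\CC)$ such that:
\begin{enumerate}[(i)]
\item $\zeta^\theta$ is a system of coordinates on $D$, and $D$ meets
$\{\Re\zeta^\theta=0\}$;
\item if $\theta'$ is close enough to $\theta$, then every point of $D$ with
$\Re\zeta^{\theta'}=0$ is unitary.
\end{enumerate}
\end{lemma}

\begin{proof}
The unitary points form a semialgebraic set. It is Zariski dense in
$\overline Y$, because $SU(2)$ characters are real and
$\overline Y\to\overline X$ is finite and surjective. It remains Zariski dense
after we remove the singular points of $\overline Y$ and the zeros of the
nonzero algebraic form $d\zeta^\theta_{k+1}\wedge\dots\wedge d\zeta^\theta_{2k}$.
The real dimension of a semialgebraic set is at least the complex dimension of
its Zariski closure. So what is left contains a real manifold $\Sigma$ of
dimension $k$.

By \eqref{eqn:eigen}, $|z_i|=|w_i|=1$ on $\Sigma$. Hence $\Sigma$ is an open
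subset of $\{\Re\zeta^\theta=0\}$, which is a $k$--manifold near $\Sigma$. Let
$D$ be a small box in the coordinates $\zeta^\theta$, centered at a point of
$\Sigma$, with $\overline D\cap\{\Re\zeta^\theta=0\}\subset\Sigma$. The smooth
functions $\log|z_i|$ and $\log|w_i|$ vanish on this intersection. So on $D$
they are bounded by a constant times $|\Re\zeta^\theta|$. At a point of $D$ with
$\Re\zeta^{\theta'}=0$ we therefore have
\[
|\Re\zeta^\theta|=|\Re\zeta^\theta-\Re\zeta^{\theta'}|
\le\mathrm{const}\cdot|\theta-\theta'|\,|\Re\zeta^\theta| .
\]
If $\theta'$ is close to $\theta$, this forces $\Re\zeta^\theta=0$, and the
point lies in $\Sigma$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Call $s$ \emph{good} if there is $\sigma\in\Gal(\Qb/K)$ such that
$\sigma y_s\in y(U_0)$ and $\sigma\bar y_s$ is unitary. For good $s$ the
conclusion of the theorem holds. Indeed, $\sigma\rho_s$ and $\sigma\bar\rho_s$
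are irreducible, so they are determined up to conjugacy by their characters.
Moreover $(z_i,w_i)\ne(1,1)$ at $y_s$, and hence also at $\sigma y_s=y(u)$, so
that $u_i\ne0$.

By Proposition~\ref{prop:generic}, it suffices to show that the points $P_s$,
for $s$ not good, are not Zariski dense in $Z$. Suppose that they are dense.
Since $Z$ has countably many $K$--subvarieties, they contain a generic sequence
$(P_\nu)$. Let $\theta_\nu$ be the $k$--tuple of unit vectors in the directions
of the filling coefficients of $P_\nu$. After passing to a subsequence, we may
assume that $\theta_\nu\to\theta$.

By \eqref{eqn:relations}, $h_{\theta_\nu}(P_\nu)=0$. So
Theorem~\ref{thm:yz}(i) and \eqref{eqn:lipschitz} give, for large $\nu$,
\[
\varepsilon\,h(P_\nu)-1\le h_\theta(P_\nu)\le|\theta-\theta_\nu|\,h(P_\nu).
\]
It follows that $h(P_\nu)$ is bounded, and then that
$h_\theta(P_\nu)\to0=h_\theta(Z)$. By Theorem~\ref{thm:yz}(ii), the Galois
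orbits of the $P_\nu$ equidistribute for the measure of $\mathcal L_\theta$.

Let $D$ be as in Lemma~\ref{lem:unitary}, and let $D'\subset y(U_0)$ be an open
neighborhood of $y(0)$ on which $\zeta^\theta_1,\dots,\zeta^\theta_k$ are
coordinates. By Lemma~\ref{lem:bundle}, $D'\times D$ has positive measure. So,
for large $\nu$, it contains a conjugate $\sigma P_\nu$. This conjugate still
satisfies \eqref{eqn:relations}, so $\Re\zeta^{\theta_\nu}=0$ at
$\sigma P_\nu$. By Lemma~\ref{lem:unitary}(ii), its second component is unitary.
Thus the coefficients of $P_\nu$ are good, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coefficients}]
Let $U_0$ be given by Theorem~\ref{thm:vanishing}. Let $s$, $\sigma$ and $u$ be
as in Theorem~\ref{thm:galois}, and put $N=M_s$. Let $n\ge2$ be even, let
$\Gamma<\pi_1(N)$ have finite index, and let $W_0$ be the permutation
representation on $\pi_1(N)/\Gamma$. By Shapiro's lemma,
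\[
H^1(\Gamma;V_{n,n})\cong
H^1\big(\pi_1(N);V_n(\rho_s)\otimes V_n(\bar\rho_s)\otimes W_0\big).
\]
The spaces of cocycles and of coboundaries are defined by linear algebra over
$\Qb$, and $W_0$ is defined over $\QQ$. Applying $\sigma$, we see that this
group has the same dimension as $H^1(\pi_1(N);E)$, where
\[
E=V_n(\sigma\rho_s)\otimes W\cong V_n(\rho_u)\otimes W,\qquad
W=V_n(\sigma\bar\rho_s)\otimes W_0 .
\]
The representation $W$ is unitary. A cocycle of $\pi_1(N)$ with values in $E$
pulls back to a cocycle of $\pi_1(M)$ that vanishes on the filling slopes. By
Theorem~\ref{thm:vanishing} the pull-back is a coboundary. Since
$\pi_1(M)\to\pi_1(N)$ is surjective, the original cocycle is a coboundary too.
\end{proof}

As explained in the introduction, Theorem~\ref{thm:main} follows.

\section{Examples}\label{sec:examples}

In this section we prove Proposition~\ref{prop:examples}, and with it
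Corollary~\ref{cor:twobridge}. In both families, the representations whose
meridians have small real traces turn out to be unitary. This is enough:

\begin{lemma}\label{lem:criterion}
Assume that there is a nonempty open set $B\subset\RR^k$ such that every
irreducible representation with $(\tr\mu_1,\dots,\tr\mu_k)\in B$ is conjugate
into $SU(2)$. Then $M$ is of unitary type.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:thurston}(ii), the traces of the $\mu_i$ define a dominant
map from the irreducible part of $X$ to $\CC^k$. Its image contains a nonempty
Zariski open set, and hence a nonempty open subset of $B$. So the Zariski
closure of the $SU(2)$ characters of $X$ has dimension $k$, and it equals $X$.
\end{proof}

\begin{lemma}\label{lem:gram}
Let $A_0=1,A_1,\dots,A_l\in SL_2(\CC)$, with $l=2$ or $3$. If the matrix
$\big(\frac12\tr A_aA_b^{-1}\big)_{a,b}$ is real and positive definite, then the
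$A_a$ have a unique common fixed point in $\mathbf H^3$.
\end{lemma}

\begin{proof}
This matrix is the Gram matrix of the $A_a$ for the quadratic form $\det$ on
$M_2(\CC)$. Choose $B_0=1,B_1,\dots,B_l\in SU(2)$ with the same Gram matrix. By
Witt's theorem, some isometry of $M_2(\CC)$ sends each $A_a$ to $B_a$. It fixes
$1$, so it is given by an element of $O(3,\CC)$ acting on the traceless
matrices. After replacing all the $B_a$ by their inverses if necessary, this
element lies in $SO(3,\CC)$, and so it is a conjugation. Finally $B_1$ and $B_2$
are rotations with distinct axes, because $1,B_1,B_2$ are linearly independent.
\end{proof}

\subsection{Two-bridge knots and links}

The group of a two-bridge knot or link of determinant $p$ is generated by two
meridians $x,y$. It has one relation, which is $wx=yw$ for a knot and $wx=xw$
for a link, where $w$ is an alternating word of length $p-1$ in $x^{\pm1}$ and
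$y^{\pm1}$. Put $t=(\tr x,\tr y)$ and $z=\tr xy$. For a knot the two entries of
$t$ are equal. The irreducible characters satisfy an equation
\[
\Phi(t,z)=0,
\]
where $\Phi$ has integer coefficients and is monic in $z$ of degree
$\lfloor(p-1)/2\rfloor$. See \cite{Riley} for knots and \cite{LT} for links.

When $t=0$ we have $x^2=y^2=-1$, and the relation reduces to $(xy)^p=(-1)^p$.
This has $\lfloor(p-1)/2\rfloor$ irreducible solutions up to conjugacy, with
distinct values of $z$ in $(-2,2)$. So all the roots of $\Phi(0,\cdot)$ are
real and simple. For small real $t$, the roots of $\Phi(t,\cdot)$ are therefore
real, and they stay in a compact subset of $(-2,2)$. Lemma~\ref{lem:gram} then
applies to $1,x,y^{-1}$. By Lemma~\ref{lem:criterion}, the exterior is of
unitary type whenever it is hyperbolic.

\subsection{Fundamental shadow links}

Remove from a tetrahedron a neighborhood of its vertices and a thinner
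neighborhood of its edges, and double the result along what is left of the four
faces. We obtain a block whose boundary consists of four pairs of pants and six
annuli. A fundamental shadow link exterior $M$ is a connected orientable
manifold obtained from finitely many blocks by gluing the pants in pairs. It is
hyperbolic \cite[\S3]{CT}. Its boundary tori are unions of the annuli, and we
take the $\mu_i$ to be their cores.

The fundamental group of a block is free on three generators $f_1,f_2,f_3$. With
$f_0=1$, the cores of the six annuli are the $f_af_b^{-1}$ with $a<b$. The group
of each pair of pants is generated by the $f_af_b^{-1}$ with $a,b$ in a subset
of three indices.

Consider a representation of $\pi_1(M)$ for which all the $\tr\mu_i$ are real
and small. In each block, the matrix $\big(\frac12\tr f_af_b^{-1}\big)$ is real
and close to the identity. By Lemma~\ref{lem:gram}, the group of each block and
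the group of each pair of pants has exactly one fixed point in $\mathbf H^3$.
Hence adjacent vertex groups in the Bass--Serre tree of the decomposition have
the same fixed point. The tree is connected, so all the vertex groups have the
same fixed point, and $\pi_1(M)$ fixes it. Thus the representation is conjugate
into $SU(2)$, and $M$ is of unitary type by Lemma~\ref{lem:criterion}. This
completes the proof of Proposition~\ref{prop:examples}.

\begin{thebibliography}{99}\small

\bibitem{Agol} I.~Agol. The virtual Haken conjecture. With an appendix by
I.~Agol, D.~Groves and J.~Manning. \emph{Doc. Math.} 18 (2013), 1045--1087.

\bibitem{Benoist} Y.~Benoist. A survey on divisible convex sets. In
\emph{Geometry, analysis and topology of discrete groups}, Adv. Lect. Math. 6,
Int. Press, 2008, 1--18.

\bibitem{BV} N.~Bergeron and A.~Venkatesh. The asymptotic growth of torsion
homology for arithmetic groups. \emph{J. Inst. Math. Jussieu} 12 (2013),
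391--447.

\bibitem{BP} M.~Boileau and J.~Porti. \emph{Geometrization of 3-orbifolds of
cyclic type}. Ast\'erisque 272, 2001.

\bibitem{BMZ} E.~Bombieri, D.~Masser and U.~Zannier. Intersecting a curve with
algebraic subgroups of multiplicative groups. \emph{Int. Math. Res. Not.}
(1999), 1119--1140.

\bibitem{Borel} A.~Borel. Commensurability classes and volumes of hyperbolic
3-manifolds. \emph{Ann. Scuola Norm. Sup. Pisa} 8 (1981), 1--33.

\bibitem{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}. Second edition, Amer. Math.
Soc., 2000.

\bibitem{CRS} T.~Chinburg, A.~W. Reid and M.~Stover. Azumaya algebras and
canonical components. arXiv:1706.00952.

\bibitem{Clozel} L.~Clozel. Motifs et formes automorphes: applications du
principe de fonctorialit\'e. In \emph{Automorphic forms, Shimura varieties, and
$L$-functions I}, Academic Press, 1990, 77--159.

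\bibitem{CLT1} D.~Cooper, D.~Long and M.~Thistlethwaite. Computing varieties of
representations of hyperbolic 3-manifolds into $SL(4,\RR)$. \emph{Experiment.
Math.} 15 (2006), 291--305.

\bibitem{CLT2} D.~Cooper, D.~Long and M.~Thistlethwaite. Flexing closed
hyperbolic manifolds. \emph{Geom. Topol.} 11 (2007), 2413--2440.

\bibitem{CT} F.~Costantino and D.~Thurston. 3-manifolds efficiently bound
4-manifolds. \emph{J. Topol.} 1 (2008), 703--745.

\bibitem{Daly} C.~Daly. Computer assisted projective rigidity.
arXiv:2408.08405.

\bibitem{DM} L.~DeMarco and N.~M. Mavraki. Elliptic surfaces and intersections
of adelic $\RR$-divisors. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{FP} S.~Francaviglia and J.~Porti. Rigidity of representations in
$SO(4,1)$ for Dehn fillings on 2-bridge knots. \emph{Pacific J. Math.} 238
(2008), 249--274.

\bibitem{Habegger} P.~Habegger. On the bounded height conjecture. \emph{Int.
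Math. Res. Not.} (2009), 860--886.

\bibitem{HP} M.~Heusener and J.~Porti. Infinitesimal projective rigidity under
Dehn filling. \emph{Geom. Topol.} 15 (2011), 2017--2071.

\bibitem{HK} C.~Hodgson and S.~Kerckhoff. The shape of hyperbolic Dehn surgery
space. \emph{Geom. Topol.} 12 (2008), 1033--1090.

\bibitem{Jeon} B.~Jeon. \emph{Hyperbolic 3-manifolds of bounded volume and trace
field degree}. Ph.D. thesis, University of Illinois, 2013.

\bibitem{JM} D.~Johnson and J.~Millson. Deformation spaces associated to compact
hyperbolic manifolds. In \emph{Discrete groups in geometry and analysis}, Progr.
Math. 67, Birkh\"auser, 1987, 48--106.

\bibitem{Kapovich} M.~Kapovich. Deformations of representations of discrete
subgroups of $SO(3,1)$. \emph{Math. Ann.} 299 (1994), 341--354.

\bibitem{LT} T.~T.~Q. L\^e and A.~T. Tran. The Kauffman bracket skein module of
two-bridge links. \emph{Proc. Amer. Math. Soc.} 142 (2014), 1045--1056.

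\bibitem{Long} D.~D. Long. Immersions and embeddings of totally geodesic
surfaces. \emph{Bull. London Math. Soc.} 19 (1987), 481--484.

\bibitem{MM} J.~March\'e and G.~Maurin. Singular intersections of subgroups and
character varieties. \emph{Math. Ann.} 386 (2023).

\bibitem{MatMur} Y.~Matsushima and S.~Murakami. On vector bundle valued harmonic
forms and automorphic forms on symmetric Riemannian manifolds. \emph{Ann. of
Math.} 78 (1963), 365--416.

\bibitem{Maurin} G.~Maurin. Courbes alg\'ebriques et \'equations
multiplicatives. \emph{Math. Ann.} 341 (2008), 789--824.

\bibitem{MP} P.~Menal-Ferrer and J.~Porti. Twisted cohomology for hyperbolic
three manifolds. \emph{Osaka J. Math.} 49 (2012), 741--769.

\bibitem{Monroe} C.~D. Monroe. Branched bending in finite-volume hyperbolic
manifolds. arXiv:2604.22004.

\bibitem{NR} W.~D. Neumann and A.~W. Reid. Rigidity of cusps in deformations of
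hyperbolic 3-orbifolds. \emph{Math. Ann.} 295 (1993), 223--237.

\bibitem{NZ} W.~D. Neumann and D.~Zagier. Volumes of hyperbolic three-manifolds.
\emph{Topology} 24 (1985), 307--332.

\bibitem{Raghunathan} M.~S. Raghunathan. On the first cohomology of discrete
subgroups of semisimple Lie groups. \emph{Amer. J. Math.} 87 (1965), 103--139.

\bibitem{Riley} R.~Riley. Nonabelian representations of 2-bridge knot groups.
\emph{Quart. J. Math. Oxford} 35 (1984), 191--208.

\bibitem{Scannell} K.~P. Scannell. Local rigidity of hyperbolic 3-manifolds
after Dehn surgery. \emph{Duke Math. J.} 114 (2002), 1--14.

\bibitem{Thurston} W.~P. Thurston. \emph{The geometry and topology of
three-manifolds}. Lecture notes, Princeton University, 1979.

\bibitem{Weil} A.~Weil. Remarks on the cohomology of groups. \emph{Ann. of
Math.} 80 (1964), 149--157.

\bibitem{Yuan} X.~Yuan. Big line bundles over arithmetic varieties.
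\emph{Invent. Math.} 173 (2008), 603--649.

\bibitem{YZ} X.~Yuan and S.-W. Zhang. \emph{Adelic line bundles on
quasi-projective varieties}. arXiv:2105.13587.

\end{thebibliography}

\end{document}
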